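# A single-exponential bound in the Parshin–Arakelov theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex curve of genus $q$ with $s$ punctures carries at most $g^{\kappa(g-1)(2q-2+s)}$ non-isotrivial families of smooth curves of genus $g\ge2$, where $\kappa$ is an explicit absolute constant. Caporaso's uniform bound was ineffective, and Heier's effective bound involves iterated exponentials. Our bound has the optimal order of growth both in the genus of the fibre and in the Euler characteristic of the base. It extends to bases of any dimension.

## 1. Introduction

We work over $\mathbb C$. Let $B$ be a smooth connected projective curve of genus $q$, and let $S\subset B$ be a set of $s$ points. Put
$$U=B\setminus S,\qquad m=2q-2+s.$$
For $g\ge 2$, let $\mathrm{Fam}_g(U)$ be the set of $U$-isomorphism classes of non-isotrivial smooth projective families of connected curves of genus $g$ over $U$. Let $P(g,q,s)$ be the supremum of $|\mathrm{Fam}_g(U)|$ over all pairs $(B,S)$ of type $(q,s)$. It is classical that $\mathrm{Fam}_g(U)$ is empty when $m\le0$, so we assume $m\ge1$.

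### Previous results

Parshin [P] and Arakelov [A] proved that $\mathrm{Fam}_g(U)$ is finite. Caporaso [C, Theorem 3.1] proved, ineffectively, that $P(g,q,s)$ is finite, and extended this to higher-dimensional bases. For compact Kähler bases, Delzant [De] showed that the number of families is bounded in terms of $g$ and the fundamental group.

The best effective bound known to me is due to Heier [H]; see [HT] for higher-dimensional fibres. It involves iterated exponentials and is at least doubly exponential in $gq+s$.

The problem of sharpening it was recently taken up by Kong, Liu and Wang [KLW]. They show that there are $g^{\Theta(g)}$ types of singular fibres. They observe that a bound $g^{O(gs)}$ would follow if a fibration were determined by the types of its singular fibres.

### New results

Throughout, $\kappa=350000$. No effort has been made to optimize this number.

**Theorem A.** For all $g\ge2$ and all $(q,s)$ with $2q-2+s\ge1$,
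$$P(g,q,s)\le g^{\kappa(g-1)(2q-2+s)}.$$

The next theorem shows that neither the dependence on the base nor the dependence on $g$ can be improved.

**Theorem B.**

1. For all $g\ge2$, $q\ge0$ and $s\ge3$, we have $P(g,q,s)\ge 2^{2q-1+s}/(84(g-1))$.
2. For every $U$ with $m\ge1$, there is $c>0$ such that $|\mathrm{Fam}_g(U)|\ge g^{cg}$ for all $g$ in an infinite arithmetic progression.

Thus, for fixed $g$, the quantity $\log P(g,q,s)$ has exact order $m$ as $m\to\infty$ with $s\geq 3$. For every fixed $U$ with $m\geq1$,
$$0<\limsup_{g\to\infty}\frac{\log|\mathrm{Fam}_g(U)|}{g\log g}<\infty .$$
We do not determine the order when $g$ and $m$ grow together. In [C], families that differ by an automorphism of $U$ are identified. Since $|\operatorname{Aut}U|\le42m$, this does not affect these conclusions.

We also obtain an effective form of [C, Theorem 3.4 and Lemma 3.5].

**Corollary C.** Let $V$ be a smooth connected projective variety of dimension $v\geq1$, and let $H$ be a very ample divisor. Let $T\subsetneq V$ be closed, with reduced divisorial part $T_1$. Then
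$$|\mathrm{Fam}_g(V\setminus T)|\le g^{\kappa(g-1)\mu},\qquad \mu=(K_V+T_1+(v-1)H)\cdot H^{v-1}.$$
In terms of degrees with respect to $H$, one has $\mu\le \deg V(\deg V-3)+\deg T_1$.

### Method

As in [P, A, C, H], we combine boundedness with rigidity. As in [H], we count components of a parameter space. The gain comes from the choice of that space and from the way its components are counted.

We present a family as a cover of $B\times\mathbb P^1$ and record its branch curve, which has geometric genus $O(gm)$ (§3). There are then two main steps.

- Such curves lie on varieties of dimension $O(gm)$ and total degree $g^{O(gm)}$. We prove this by comparing the degree with a Hurwitz number, using positivity of direct images (§4).
- Stratifying these varieties by the number of distinct zeros of the discriminant gives only $g^{O(gm)}$ strata. Bézout's theorem alone would lose a factor $\log m$ in the exponent, and a multiplicity estimate removes this loss (§5).

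By rigidity, each stratum accounts for at most $g^{O(g)}$ families (§6).

## 2. Notation and quoted results

Since $m\ge1$, we have $q\le m$ and $s\le3m$. Fix a point $o\in B$ and put
$$d=6(g-1),\quad b=14(g-1),\quad k=142m,\quad n=372bm,\quad D=1030bm.$$
Then $b\ge14$ and $7g\le b\le g^4$.

For a finite map $\pi:R\to B$ of smooth curves, $\mathrm{Br}(\pi)$ denotes the push-forward of the ramification divisor. Projective spaces and projective bundles parametrize lines.

We use the following standard results.

**(F1) Fibred surfaces** ([A], [DM], [F], [BHPV]). Let $f:X\to B$ be a relatively minimal non-isotrivial fibration of genus $g\ge2$, with $X$ smooth. Put $\chi_f=\deg f_*\omega_{X/B}$. Then $K_{X/B}$ is nef and $K_{X/B}^2\le12\chi_f$. If the 3-torsion of the Jacobian of the generic fibre is rational, then $f$ is semistable. If $f$ is semistable and smooth over $U$, then $\chi_f\le gm/2$ (the Arakelov inequality).

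**(F2) Weak positivity** ([V1], [V2, Chapter 2]). A vector bundle $G$ on a smooth projective variety $T$ is *weakly positive* if the following holds. For every ample line bundle $H$ and every integer $\alpha>0$, there is $c>0$ such that $\mathrm{Sym}^{\alpha c}G\otimes H^c$ is generically generated by global sections. The same then holds for all multiples of $c$. On a curve, weakly positive means nef.

The notion extends to torsion-free sheaves. It is preserved by direct sums and by passing to a larger torsion-free sheaf of the same rank.

If $p:Y\to T$ is a surjective morphism of smooth projective varieties, then $p_*\omega_{Y/T}^{j}$ is weakly positive for $j\ge1$. So is $p_*(\omega_{Y/T}\otimes A)$ for every globally generated line bundle $A$.

**(F3) Rigidity.** The Isom scheme of two smooth families of curves of genus $g\geq2$ is finite and unramified over the base [DM]. A non-isotrivial family over $U$ is determined up to $U$-isomorphism by the conjugacy class of its monodromy $\pi_1(U)\to\mathrm{Mod}_g$ in the mapping class group (Imayoshi–Shiga [IS]; see also [M]).

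**(F4) Hurwitz spaces** [Fu1]. A cover of $\mathbb P^1$ is *simple* if its branch divisor is reduced. Connected simple covers of degree $d\ge3$ with $b$ branch points have a fine moduli space $\mathrm{Hur}_{d,b}$. It is finite étale, of degree at most $\binom d2^b$, over the space $\mathrm{Conf}_b$ of $b$-element subsets of $\mathbb P^1$.

**(F5) Stable maps** ([FP], [Vi]). Stable maps to $B$ of genus $\gamma$ and degree $b$ form a proper Deligne–Mumford stack, with projective coarse space $\overline M_\gamma(B,b)$. This stack admits a finite surjective morphism from a projective scheme.

**(F6) Multiplicities** [Fu2, §12.4]. Let $Y$ be a subvariety of a projective space. Let $\mu$ be a homogeneous polynomial that does not vanish identically on $Y$ and that vanishes to order at least $c$ at a point $z\in Y$. Then $\operatorname{mult}_z(Y\cdot\operatorname{div}\mu)\ge c\operatorname{mult}_zY$.

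## 3. A branch curve of small genus

Let $f:X\to B$ be the relatively minimal model of an element of $\mathrm{Fam}_g(U)$, and write $K=K_{X/B}$.

**Lemma 3.1.** We have $K^2\le42gm$.

*Proof.* Take a connected étale cover of $U$, of degree $e$, that trivializes the 3-torsion of the Jacobian. Complete it to $\rho:B'\to B$, and let $q'$ be the genus of $B'$. Then $2q'-2\le em$. The relatively minimal model $f':X'\to B'$ of the pull-back is semistable, so $\chi_{f'}\le gem/2$.

Pull-back of 2-forms along $X'\dashrightarrow X$ gives an injection $\rho^*f_*\omega_X\to f'_*\omega_{X'}$ of bundles of rank $g$. Comparing degrees,
$$e\bigl(\chi_f+g(2q-2)\bigr)\le\chi_{f'}+g(2q'-2)\le\tfrac32gem.$$
Hence $\chi_f\le\frac32gm+2g\le\frac72gm$. Now apply $K^2\le12\chi_f$. ∎

**Proposition 3.2.** There exist a rational function $\phi$ on $X$, a smooth connected projective curve $R$, and morphisms $\pi:R\to B$ and $\psi:R\to\mathbb P^1$ with the following properties.

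1. $\deg\pi=b$, $\ \deg\mathrm{Br}(\pi)\le371bm$, and $\deg\psi\le141bm$.
2. For general $t\in B$, the map $\phi:X_t\to\mathbb P^1$ is a simple cover of degree $d$, and its set of $b$ branch points is $\psi(\pi^{-1}(t))$.

*Proof.* Choose divisors $A_0,A_1$ on $B$ of degrees $2q$ and $q+1$. Choose independent sections $a_0,a_1$ of $\mathcal O(A_1)$ and a point $t\in U$ with $a_0(t)\ne0$. Put
$$L=3K+f^*(A_0+A_1),\qquad\Lambda=2L+K.$$
Both divisors are nef.

The bundle $f_*\mathcal O(3K)$ is nef by (F2). Serre duality therefore gives $H^1(B,f_*\mathcal O(3K)\otimes\mathcal O(A_0-t))=0$. It follows that the sections of $3K+f^*A_0$, and hence those of $L$, restrict onto the complete very ample system $|3K_{X_t}|$.

Take general $u,v\in H^0(X,L)$ and put $\phi=v/u$. A general pencil in a very ample system is a Lefschetz pencil. So $\phi|_{X_t}$ is a simple cover of degree $d$, with $2g-2+2d=b$ branch points. Its ramification divisor is cut out by the relative Wronskian
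$$W(u,v)=u\,\mathrm dv-v\,\mathrm du\in H^0(X,\Lambda).$$

Fix $u$, and consider the linear system $\{W(u,v)\}_v$. It has no base point on $X_t$, because $|3K_{X_t}|$ is very ample and $u|_{X_t}$ has simple zeros. So its fixed part is vertical, and the rational map it defines is nonconstant on general fibres of $f$.

For a general section $v_0$ of $3K+f^*A_0$, we have
$$W(u,a_1v_0)/W(u,a_0v_0)=a_1/a_0,$$
which is a nonconstant function on $B$. The image of the rational map is therefore a surface. By Bertini's theorem, for general $v$ the divisor of $W(u,v)$ is the sum of an integral curve $\Gamma$ and an effective vertical divisor.

Let $R$ be the normalization of $\Gamma$, and let $\pi,\psi$ be induced by $f,\phi$. Then $\deg\pi=b$, and (2) holds.

Put $a=\deg(A_0+A_1)=3q+1\le4m$. Since $\Gamma$ is not a component of the vertical part, $\Gamma^2\le\Gamma\cdot\Lambda$. By adjunction, nefness and Lemma 3.1,
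$$\deg\mathrm{Br}(\pi)\le\Gamma\cdot(\Gamma+K)\le\Lambda\cdot(\Lambda+K)=56K^2+60a(g-1)\le2592gm,$$
$$\deg\psi\le L\cdot\Gamma\le L\cdot\Lambda=21K^2+26a(g-1)\le986gm.$$
As $7g\le b$, this proves (1). ∎

### Equations for branch curves

For a cover $\pi:R\to B$, write $\mathcal N_R=\omega_R\otimes\pi^*\mathcal O(ko)$. An *admissible datum* consists of:

- a smooth connected projective curve $R$ and a cover $\pi:R\to B$ of degree $b$, with $\deg\mathrm{Br}(\pi)\le371bm$;
- a nonzero section $\sigma$ of the line bundle $\mathcal O(no)$ whose divisor of zeros satisfies $\operatorname{div}\sigma\ge\mathrm{Br}(\pi)$;
- two sections $\eta_0,\eta_1\in H^0(R,\mathcal N_R)$, not both zero.

After division by the differential $\mathrm d\pi$, we regard the $\eta_i$ as rational sections of $\pi^*(\omega_B(ko))$. Their poles are bounded by the ramification divisor. Define
$$F=\sigma\cdot\mathrm{Nm}_{R/B}(x_0\eta_1-x_1\eta_0).\tag{1}$$
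The poles of the norm are bounded by $\mathrm{Br}(\pi)$, so $\sigma$ cancels them. Thus $F$ is a nonzero element of the fixed vector space
$$\mathcal F=H^0(B,M)\otimes\mathbb C[x_0,x_1]_b,\qquad M=\omega_B(ko)^{\otimes b}\otimes\mathcal O(no).$$
We call such an $F$ an *admissible form*. Note that
$$\deg M\le(1+142+372)bm=D/2.\tag{2}$$

**Corollary 3.3.** For each $X\in\mathrm{Fam}_g(U)$ there are a rational function $\phi$ on $X$ and an admissible form $F_X$ with the following property. For general $t\in B$, the binary form $F_X(t)$ has $b$ distinct roots, and these are the branch points of the simple degree $d$ cover $\phi|_{X_t}$.

*Proof.* Take $\phi,R,\pi,\psi$ from Proposition 3.2, and let $\gamma$ be the genus of $R$. The line bundle $\mathcal N_R\otimes\psi^*\mathcal O(-1)$ has degree at least $2\gamma-2+bm\ge\gamma$, so it has a nonzero section. Hence $\psi=\eta_1/\eta_0$ for some $\eta_0,\eta_1\in H^0(R,\mathcal N_R)$.

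The divisor $no-\mathrm{Br}(\pi)$ has degree at least $bm\ge q$, so a suitable $\sigma$ exists. Define $F_X$ by (1). ∎

## 4. The degree of the space of admissible forms

**Proposition 4.1.** There are irreducible closed subvarieties $V_i\subset\mathbb P(\mathcal F)$ whose union contains all admissible forms, with
$$\dim V_i\le D,\qquad\sum_i\deg V_i\le b^{3D}.$$

*Proof.* **Step 1: the space of pairs $(\pi,[\sigma])$.** Let
$$\mathcal H\subset\bigsqcup_\gamma\overline M_\gamma(B,b)\times|no|$$
be the locally closed set of pairs $(\pi,[\sigma])$ that occur in admissible data.

Put $w=\deg\mathrm{Br}(\pi)$. The normal sheaf $\pi^*T_B/T_R$ is a torsion sheaf of length $w$. So the deformation space of the cover $\pi$ is smooth of dimension $w$. Since $n-w\ge bm\ge2q$, the choices of $[\sigma]$ form a projective bundle of relative dimension $n-w-q$ over it. Therefore $\mathcal H$ has pure dimension
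$$\tau=n-q=\dim|no|.$$

The map $\mathcal H\to|no|$ has finite fibres, by the Riemann existence theorem. So each irreducible component $\mathcal H_i$ dominates $|no|$, with some degree $\Delta_i$.

A general member of $|no|$ is reduced. For a cover lying over such a member, the local monodromy at each of the $n$ points is the identity or a transposition. Counting monodromy homomorphisms gives
$$\sum_i\Delta_i\le(b!)^{2q}\Bigl(1+\tbinom b2\Bigr)^n\le b^{2qb+2n}\le b^D.\tag{3}$$

Fix $i$. It suffices to construct an irreducible variety $V_i$ that contains the forms arising from $\mathcal H_i$ and satisfies $\dim V_i\le D$ and $\deg V_i\le(2b)^D\Delta_i$.

**Step 2: a weakly positive bundle.** By (F5) and resolution of singularities, there is a smooth connected projective variety $T$ with the following properties. It maps onto the closure of $\mathcal H_i$, generically finitely and with some degree $e$. It also carries the corresponding family of stable maps
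$$p:\mathcal R\to T,\qquad\pi:\mathcal R\to B.$$

Let $\beta$ be the pull-back to $T$ of $\mathcal O_{|no|}(1)$. It is nef, and its top self-intersection is
$$(\beta^\tau)=e\Delta_i.$$
There is a tautological section $\sigma$ of $\beta\boxtimes\mathcal O(no)$ on $T\times B$.

The variety $\mathcal R$ is Cohen–Macaulay, and it is singular only at nodes of fibres. These form a set of codimension at least two, so $\mathcal R$ is normal. Put
$$E=p_*\bigl(\omega_{\mathcal R/T}\otimes\pi^*\mathcal O(ko)\bigr),\qquad G=E\oplus E.$$

On every fibre of $p$ we have $H^0(\pi^*\mathcal O(-ko))=0$. By Serre duality, $E$ is a vector bundle of rank $\gamma-1+kb$ whose formation commutes with base change. The rank of $G$ is therefore
$$r=b(2q-2)+w+2kb\le656bm.$$
In particular, $\tau+r\le D$.

The line bundle $\mathcal O(ko)$ is globally generated, since $k\ge2q$. Applying (F2) to a resolution of $\mathcal R$ gives a weakly positive subsheaf of $E$ of full rank. Hence $E$ and $G$ are weakly positive.

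**Step 3: formula (1) has no poles over $T$.** The morphism $\Pi=(p,\pi):\mathcal R\to T\times B$ is proper and generically finite of degree $b$. The relative differential $\mathrm d\pi$ is a nonzero section of $\omega_{\mathcal R/T}\otimes\pi^*\omega_B^{-1}$. We claim that
$$\Pi_*\operatorname{div}(\mathrm d\pi)\le\operatorname{div}\sigma.\tag{4}$$

Along components that dominate $T$, this holds by the definition of $\mathcal H$. Now consider a component of $\operatorname{div}(\mathrm d\pi)$ that does not dominate $T$. It lies over a divisor of $T$, and it is swept out by components of fibres of $p$ on which $\mathrm d\pi$ vanishes. The fibres are reduced and the characteristic is zero, so $\pi$ is constant on each such fibre component. Hence $\Pi$ contracts this divisor, and it contributes nothing to (4). This proves the claim.

Let $\eta$ be a nonzero section of $E$ over an open set $T'\subset T$. On $T'\times B$ we have
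$$\operatorname{div}\bigl(\sigma\cdot\mathrm{Nm}(\eta/\mathrm d\pi)\bigr)=\operatorname{div}\sigma+\Pi_*\operatorname{div}\eta-\Pi_*\operatorname{div}(\mathrm d\pi)\ge0.$$
So (1) defines a regular map $G\to\mathcal F\otimes\beta$ over all of $T$, homogeneous polynomial of degree $b$ on the fibres. It induces a rational map
$$\Phi:\mathbb P(G)\dashrightarrow\mathbb P(\mathcal F),$$
given by sections of $\mathcal L=\mathcal O_{\mathbb P(G)}(b)\otimes\beta$.

Let $V_i$ be the closure of the image of $\Phi$. Since $E$ commutes with base change, $V_i$ contains every admissible form arising from $\mathcal H_i$.

**Step 4: $\Phi$ is generically finite, of degree at least $e$.** The line bundle $\mathcal N_R$ has degree at least $2\gamma+1$, so it is very ample. Hence a general pair $(\eta_0,\eta_1)$ has no common zero, and $\psi=\eta_1/\eta_0$ separates the points of a chosen unramified fibre of $\pi$.

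For such a pair, $(\pi,\psi):R\to B\times\mathbb P^1$ is birational onto its image. The divisor of $F$ is the sum of this image and $(\operatorname{div}\sigma-\mathrm{Br}(\pi))\times\mathbb P^1$. Thus $[F]$ determines the point $(\pi,[\sigma])$ of $\mathcal H_i$, and it determines $\psi$ up to the finite group $\operatorname{Aut}(R/B)$. In turn, $\psi$ determines $(\eta_0,\eta_1)$ up to a scalar. So $\Phi$ is generically finite, and
$$\dim V_i=\tau+r-1\le D.$$

The $e$ points of $T$ over a general point of $\mathcal H_i$ carry isomorphic data, so they produce the same forms. Hence $\deg\Phi\ge e$.

**Step 5: counting sections.** Resolve the indeterminacy of $\Phi$. The pull-back of $\mathcal O_{V_i}(1)$ is then a nef and big subsheaf of the pull-back of $\mathcal L$. By Step 4, as $j\to\infty$,
$$h^0(\mathcal L^j)\ge(1+o(1))\,e\deg V_i\,\frac{j^{\tau+r-1}}{(\tau+r-1)!}.\tag{5}$$

Fix an ample line bundle $H$ on $T$ and an integer $\ell>0$. For all sufficiently divisible $j$, weak positivity shows that $\mathrm{Sym}^{bj}G\otimes H^{j/\ell}$ is generically generated by global sections. Choose global sections that form a basis at the generic point, and dualize. This gives an injection
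$$\mathrm{Sym}^{bj}G^\vee\hookrightarrow\bigl(H^{j/\ell}\bigr)^{\oplus\binom{bj+r-1}{r-1}}.$$
The class $\beta+H/\ell$ is ample. Therefore, for these $j$,
$$h^0(\mathcal L^j)=h^0\bigl(T,\mathrm{Sym}^{bj}G^\vee\otimes\beta^{j}\bigr)\le(1+o(1))\,\frac{(bj)^{r-1}}{(r-1)!}\cdot\frac{j^\tau\,(\beta+H/\ell)^\tau}{\tau!}.$$
Compare this with (5). Letting first $j\to\infty$ and then $\ell\to\infty$, we obtain
$$e\deg V_i\le\binom{\tau+r-1}{\tau}b^{r-1}(\beta^\tau)\le(2b)^D\,e\Delta_i.$$
The uncontrolled degree $e$ cancels. Summing over $i$ and using (3) gives $\sum_i\deg V_i\le(2b)^Db^D\le b^{3D}$. ∎

## 5. Counting discriminant strata

Let $1_S$ be the canonical section of $\mathcal O(S)$. For $F\in\mathcal F$, put
$$\delta(F)=1_S\cdot\operatorname{disc}(F)\in H^0(B,Q),\qquad Q=M^{2b-2}(S).$$
The map $\delta$ is homogeneous polynomial of degree $2b-2$. By (2), the degree $N=\deg Q$ is at most $(b-1)D+s$.

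When $\delta(F)\ne0$, let $\nu(F)$ be the number of *distinct* zeros of $\delta(F)$ on $B$. The next lemma is a version of the Sylvester matrix for a curve of any genus.

**Lemma 5.1.** There is a matrix $\mathsf S(F)$, whose entries are homogeneous polynomials of degree $2b-2$ in $F$, such that whenever $\delta(F)\ne0$,
$$\operatorname{rank}\mathsf S(F)=N+3q+1+\nu(F)\le2bD.$$

*Proof.* Let $J$ be the bundle of first jets of $Q$. It has rank $2$ and degree $2N+2q-2$. Fix a line bundle $A$ of degree $2N+4q$. Pairing with the first jet of $\delta(F)$ defines a linear map
$$\mathsf S(F):H^0(J^\vee\otimes A)\to H^0(A),$$
which depends linearly on $\delta(F)$.

The zero scheme of this jet is $\Theta=\operatorname{div}\delta(F)-(\operatorname{div}\delta(F))_{\rm red}$, which has degree $N-\nu(F)$. There is an exact sequence
$$0\to\det J^\vee\otimes A(\Theta)\to J^\vee\otimes A\to A(-\Theta)\to0.$$
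Both outer terms have degree greater than $2q-2$. So the image of $\mathsf S(F)$ is $H^0(A(-\Theta))$, of dimension $N+3q+1+\nu(F)$. This is at most
$$2N+3q+1\le2(b-1)D+10m\le2bD.\qquad∎$$

Let $V\subset\mathbb P(\mathcal F)$ be an irreducible closed subvariety of dimension at most $D$. Put $V^\circ=V\cap\{\delta\ne0\}$, and assume that this set is nonempty. By Lemma 5.1, the sets $\{\nu\le a\}$ are closed in $V^\circ$.

A *stratum* of $V$ is an irreducible component of one of these sets. For an irreducible closed subset $Y\subset V^\circ$, let $\nu(Y)$ be the maximal value of $\nu$ on $Y$, which is also its generic value.

**Lemma 5.2.** Let $Z$ be a stratum, and let $Y\supset Z$ be irreducible and closed in $V^\circ$. Then
$$\nu(Y)-\nu(Z)\ge\dim Y-\dim Z.$$

*Proof.* We first show that $Y\cap\{\nu<\nu(Y)\}$ is empty or of pure codimension one in $Y$. Map $Y$ to $\mathrm{Sym}^NB$ by $F\mapsto\operatorname{div}\delta(F)$. Let $Y'$ be an irreducible component of $Y\times_{\mathrm{Sym}^NB}B^N$ that maps onto $Y$. The map $Y'\to Y$ is finite.

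On $Y'$, the zeros of $\delta$ are given by morphisms $z_1,\dots,z_N:Y'\to B$. The preimage of $\{\nu<\nu(Y)\}$ is the union of the loci $\{z_i=z_j\}$, taken over the pairs with $z_i\not\equiv z_j$. Each such locus is the support of a Cartier divisor. This proves the assertion.

Now use induction on $\dim Y-\dim Z$, the case $Y=Z$ being trivial. If $Y\ne Z$, then $\nu(Y)>\nu(Z)$ by the definition of a stratum. So $Z$ lies in an irreducible closed subset $Y_1\subset Y$ of codimension one with $\nu(Y_1)\le\nu(Y)-1$. Apply the induction hypothesis to $Y_1$. ∎

**Proposition 5.3.** The variety $V$ has at most $b^{3D}\deg V$ strata.

*Proof.* For each irreducible closed subset $Y\subset V^\circ$, choose a minor $\mu_Y$ of $\mathsf S$ that does not vanish identically on $Y$ and whose size is the generic rank of $\mathsf S$ on $Y$. By Lemma 5.1, $\deg\mu_Y\le4b^2D$.

Define effective cycles $\mathcal C_i$ of pure codimension $i$ on $V^\circ$ as follows. Put $\mathcal C_0=[V^\circ]$. If $\mathcal C_i=\sum c_Y[Y]$, put
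$$\mathcal C_{i+1}=\sum c_Y\,(Y\cdot\operatorname{div}\mu_Y).$$
We measure degrees by taking closures in $\mathbb P(\mathcal F)$. Bézout's theorem gives
$$\deg\mathcal C_j\le(4b^2D)^j\deg V.\tag{6}$$

We claim that *every stratum $Z$ of codimension $j$ occurs in $\mathcal C_j$ with coefficient at least $j!$.*

Choose a smooth point $z\in Z$ such that every component of $\mathcal C_0,\dots,\mathcal C_j$ passing through $z$ contains $Z$. Let $Y$ be a component of $\mathcal C_i$ through $z$, where $i<j$. By Lemmas 5.1 and 5.2, the rank of $\mathsf S(z)$ is smaller than the generic rank on $Y$ by at least $j-i$.

The square matrix with determinant $\mu_Y$ therefore has corank at least $j-i$ at $z$. So $\mu_Y$ vanishes at $z$ to order at least $j-i$. By (F6),
$$\operatorname{mult}_z\mathcal C_{i+1}\ge(j-i)\operatorname{mult}_z\mathcal C_i.$$
Hence $\operatorname{mult}_z\mathcal C_j\ge j!$. The only possible component of $\mathcal C_j$ through $z$ is $Z$, which is smooth at $z$. This proves the claim.

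By (6) and the claim, the number of strata is at most
$$\deg V\sum_{j=0}^D\frac{(4b^2D)^j}{j!}\le\deg V\,(4b^2)^D\exp(D)\le b^{3D}\deg V,$$
because $4\exp(1)<14\le b$. ∎

## 6. Proof of Theorem A and Corollary C

For each $X\in\mathrm{Fam}_g(U)$, fix $\phi$ and $F_X$ as in Corollary 3.3. Then $\delta(F_X)\ne0$.

For a stratum $Z$, put $Z^*=\{F\in Z:\nu(F)=\nu(Z)\}$. This is a dense open subset of an irreducible variety, so it is path connected in the classical topology.

Every $F\in V_i^\circ$ lies in $Z^*$ for some stratum $Z$ of $V_i$: take for $Z$ a component of $\{\nu\le\nu(F)\}$ through $F$. By Propositions 4.1 and 5.3, the points $[F_X]$ are therefore covered by at most $b^{6D}$ sets $Z^*$.

**Lemma 6.1.** For each stratum $Z$, at most $b^{2b}$ elements $X\in\mathrm{Fam}_g(U)$ satisfy $[F_X]\in Z^*$.

*Proof.* For $F\in Z^*$, let $\Sigma_F\supset S$ be the set of zeros of $\delta(F)$, and put $U_F=B\setminus\Sigma_F$. The roots of $F$ define a morphism
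$$c_F:U_F\to\mathrm{Conf}_b.$$
Fix $F_0\in Z^*$. By (F4), the map $c_{F_0}$ has at most $\binom d2^b\le b^{2b}$ continuous lifts to $\mathrm{Hur}_{d,b}$. We attach such a lift to each $X$ with $[F_X]\in Z^*$, and show that it determines $X$.

Over a dense open subset of $U_{F_X}$, the pair $(X,\phi)$ defines a lift of $c_{F_X}$ to $\mathrm{Hur}_{d,b}$. Since $\mathrm{Hur}_{d,b}\to\mathrm{Conf}_b$ is finite, this extends to a lift $\tilde c_X$ on all of $U_{F_X}$. By the finiteness of Isom schemes, the pull-back of the universal curve under $\tilde c_X$ is isomorphic to the restriction of $X$ to $U_{F_X}$.

Choose a path $(F_t)_{0\le t\le1}$ in $Z^*$ from $F_0$ to $F_1=F_X$. The divisors of $\delta(F_t)$ vary continuously, and their supports have constant cardinality. So the points of $\Sigma_{F_t}$ move continuously without colliding. Since every $\Sigma_{F_t}$ contains $S$, the points of $S$ do not move.

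By isotopy extension, there is an isotopy $h_t$ of $B$ that fixes $S$ pointwise, with $h_0=\mathrm{id}$ and $h_t(\Sigma_{F_0})=\Sigma_{F_t}$. Consider the homotopy
$$c_{F_t}\circ h_t:U_{F_0}\to\mathrm{Conf}_b.$$
Lift it to $\mathrm{Hur}_{d,b}$, starting from $\tilde c_X\circ h_1$ at $t=1$. At $t=0$ we obtain a lift $\lambda_X$ of $c_{F_0}$.

The pull-backs of the universal curve under the homotopic maps $\lambda_X$ and $\tilde c_X\circ h_1$ have conjugate monodromy. The second of these is the pull-back of $X$ under $h_1:U_{F_0}\to U$. The map $h_1$ is homotopic to the inclusion $\iota:U_{F_0}\to U$.

Thus $\lambda_X$ determines, up to conjugacy, the composite
$$\pi_1(U_{F_0})\xrightarrow{\ \iota_*\ }\pi_1(U)\longrightarrow\mathrm{Mod}_g,$$
where the second map is the monodromy of $X$. As $\iota_*$ is surjective, $\lambda_X$ determines the monodromy of $X$. By (F3), it determines $X$. ∎

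*Proof of Theorem A.* By Lemma 6.1 and the inequality $b\le g^4$,
$$|\mathrm{Fam}_g(U)|\le b^{6D+2b}\le b^{6182\,bm}\le g^{56\cdot6182\,(g-1)m}\le g^{\kappa(g-1)m}.\qquad∎$$

*Proof of Corollary C.* We may assume $v\ge2$. Take finitely many distinct elements $X_i\in\mathrm{Fam}_g(V\setminus T)$. Let $B$ be the intersection of $v-1$ general members of $|H|$, and put $S=B\cap T$. By adjunction, $2q-2+s=\mu$. The bound on $\mu$ in terms of degrees follows from $q\le\binom{\deg V-1}2$.

Each $X_i$ remains non-isotrivial on $U=B\setminus S$, because curves of this kind join general pairs of points of $V$.

For $i\ne j$, the finite morphism $\operatorname{Isom}(X_i,X_j)\to V\setminus T$ has no section. Since the base is normal, each reduced irreducible component is either non-dominant or of degree at least two. The general curve $U$ is not contained in the image of any non-dominant component. By Bertini's irreducibility theorem, its preimage in each dominant component is irreducible, and it is generically étale of degree at least two over $U$.

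So the Isom scheme has no section over $U$, and the restrictions $X_i|_U$ are pairwise non-isomorphic. Now apply Theorem A. If $\mu\le0$, there are no families at all. ∎

## 7. Proof of Theorem B

The notation in this section is independent of §§3–6.

### Part (1)

Let $B$ be the smooth projective model of $z^{2q+1}=t(t-1)$. It has genus $q$, and it has exactly one point over each of $t=0,1,\infty$. Let $S$ be any set of $s$ points containing these three.

Let $p(x)$ be the scalar multiple of $x^{2g}(1-x)$ whose critical values are $0$ and $1$. The equation $y^2=p(x)-t$ defines a smooth family $Y\to U$ of hyperelliptic curves of genus $g$. At $t=1$ it degenerates to a stable curve with one node, so it is not isotrivial.

Using the hyperelliptic involution, twist $Y$ by each of the $2^{2q-1+s}$ characters $\chi:\pi_1(U)\to\mathbb Z/2$. This gives families $Y^\chi\in\mathrm{Fam}_g(U)$.

On the universal cover of $U$, an isomorphism $Y^\chi\cong Y^{\chi'}$ becomes an automorphism $\alpha$ of the pull-back of $Y$ that intertwines the two twisted actions of $\pi_1(U)$. The pair $(\chi,\alpha)$ determines $\chi'$, and $\alpha$ is determined by its restriction to one fibre. By Hurwitz's bound, each isomorphism class contains at most $84(g-1)$ of the twists. ∎

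### Part (2)

We need a packing estimate of the kind used for the de Franchis theorem in [HS] and [K].

**Lemma 7.1.** Let $Y$ and $C$ be smooth connected projective curves of genera $g$ and $h\ge2$. There are at most $3^{4gh}$ morphisms $Y\to C$ of any given degree $e\geq1$.

*Proof.* For such a morphism $\psi$, let $v_\psi$ be the Künneth component of the class of its graph in $H^1(Y,\mathbb R)\otimes H^1(C,\mathbb R)$. This space has dimension $4gh$. By the Hodge index theorem, the negative of the intersection form is positive definite on the span of the $v_\psi$.

Each graph has self-intersection $e(2-2h)$, and distinct graphs intersect non-negatively. This gives $\|v_\psi\|^2=2eh$, and $\langle v_\psi,v_{\psi'}\rangle\le2e$ for $\psi\ne\psi'$.

So the $v_\psi$ lie on a sphere of radius $\varrho=\sqrt{2eh}$ and have mutual distances at least $\varrho$. The open balls of radius $\varrho/2$ around them are disjoint and lie in a ball of radius $3\varrho/2$. Comparing volumes gives the bound. ∎

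**One family.** We use the Kodaira–Parshin construction. Choose a cover $\theta:C\to B$, étale over $U$, with $C$ of genus $h\ge2$. If $q\ge2$, take the identity. Otherwise, take a Galois cover with all ramification indices over $S$ at least $4$; such a cover exists because $\pi_1(U)$ is residually finite. Put
$$W=\{(x,y)\in U\times C:\theta(y)\ne x\}.$$

The fibre bundle $W\to U$ has a continuous section. If $s>0$, use a constant section with value in $\theta^{-1}(S)$. If $s=0$, then $C=B$. In that case, retracting $B$ onto a non-separating circle and then rotating the circle gives a continuous self-map without fixed points, and we use its graph.

Hence $\pi_1(W)=\Pi\rtimes\pi_1(U)$, where $\Pi$ is the fundamental group of a fibre, a finitely generated free group. Choose a characteristic subgroup $\Pi_0\subset\Pi$, of finite index $a$, that contains no simple loop around a puncture. The subgroup $\Pi_0\rtimes\pi_1(U)$ defines a finite étale cover of $W$. Let $X_0$ be the normalization of $U\times C$ in this cover.

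The divisor $(U\times C)\setminus W$ is étale over $U$, so $X_0\to U$ is a smooth projective family. Its fibre over $x$ is a connected cover of $C$ of degree $a$, branched exactly at $\theta^{-1}(x)$. Let $g_0\ge2$ be the genus of this fibre.

**Many families.** Let $\ell\equiv1\pmod a$. The curve $C$ has at least $(\ell-1)!$ pairwise non-isomorphic connected étale covers $C'\to C$ of degree $\ell$. Indeed, $\pi_1(C)$ surjects onto a free group of rank two. We may send one generator to a fixed $\ell$-cycle, whose centralizer has order $\ell$, and the other generator to any permutation.

For each such cover, put $X'=X_0\times_CC'$. The fibres of $X'\to U$ are connected, since $\gcd(a,\ell)=1$. They are étale over the fibres of $X_0$, so they have genus
$$g=1+\ell(g_0-1).$$
The branch locus of $X'_x\to C$ moves with $x$. By the de Franchis theorem, $X'$ is not isotrivial.

Fix $x\in U$. We bound the number of covers $C'$ for which $X'_x$ is isomorphic to a given curve $Y$. By Lemma 7.1, there are at most $3^{4gh}$ morphisms $Y\to C$ of degree $a\ell$. Each has at most $(a\ell)^a$ intermediate covers of degree $\ell$ over $C$, since such a cover is determined by a block of size $a$ for the monodromy action on a general fibre. Therefore
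$$|\mathrm{Fam}_g(U)|\ge\frac{(\ell-1)!}{3^{4gh}(a\ell)^a}.$$
The numbers $a$, $h$ and $g_0$ do not depend on $\ell$. So the logarithm of the right-hand side is $(1+o(1))\,g\log g/(g_0-1)$ as $\ell\to\infty$. This proves (2). ∎
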